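# The simple type conjecture for Seiberg–Witten invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed, connected, oriented smooth four-manifold with $b^+>1$ has Seiberg–Witten simple type. The proof applies Taubes's perturbation by a large self-dual harmonic form to $U(2)$ monopoles with two spinors, and localizes with respect to a circle action.

## 1. Introduction

Let $X$ be a closed, connected, oriented smooth four-manifold with $b^+(X)>1$. The Seiberg–Witten moduli space of a spin$^c$ structure $\mathfrak s$ has expected dimension
$$d(\mathfrak s)=\tfrac14\big(c_1(\mathfrak s)^2-2\chi(X)-3\sigma(X)\big).$$
Given a homology orientation, evaluation on the moduli space defines a linear map
$$SW_{X,\mathfrak s}:\ \mathbb A(X)=\mathbb Z[U]\otimes\Lambda^*H_1(X;\mathbb Z)\longrightarrow\mathbb Z ,$$
where $U$ is the point class, of degree two. The numerical invariant is $SW_X(\mathfrak s)=SW_{X,\mathfrak s}(U^{d(\mathfrak s)/2})$. It is zero by definition if $d(\mathfrak s)$ is odd or negative.

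The *simple type conjecture* asserts that $SW_X(\mathfrak s)\ne0$ implies $d(\mathfrak s)=0$. It arose from Witten's paper [W]; see [KM, Conjecture 1.6.2]. We prove a stronger statement.

**Theorem 1.1.** *Let $X$ be a closed, connected, oriented smooth four-manifold with $b^+(X)>1$. Then*
$$SW_{X,\mathfrak s}(U\cdot a)=0$$
*for every spin$^c$ structure $\mathfrak s$ and every $a\in\mathbb A(X)$. In particular, $X$ has simple type.*

The hypothesis on $b^+$ is needed, as $\mathbb{CP}^2$ shows. One cannot replace $U$ by an arbitrary class of positive degree, as $K3\,\#\,(S^1\times S^3)$ shows.

**Previous results.** The conjecture was proved for Kähler surfaces by Witten [W] and for symplectic manifolds by Taubes [T1]. The adjunction inequalities of Ozsváth and Szabó [OS2] imply it when $X$ contains a non-torsion embedded surface of genus $g\geq1$ and square $2g-2$.

For arbitrary smooth structures, the known results were divisibility statements, beginning with Bauer and Furuta [BF]. Kato, Nakamura and Yasui [KNY] proved the conjecture mod 2 when $b^+-b_1$ is positive and congruent to $3$ mod $4$, under a condition on cup products. If $b_1=0$ and a prime $p$ divides neither $SW_X(\mathfrak s)$ nor $(b^+-1)/2$, then $d(\mathfrak s)\le 2p-4$; see [KKNY] and [Ba] for this and refinements.

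**Corollary 1.2.** *Let $X$ be as in Theorem 1.1 and suppose $SW_X(\mathfrak s)\neq0$. Then $\mathfrak s$ is induced by an almost complex structure. If also $b_1(X)\le1$, every embedded oriented surface $\Sigma$ of genus $g>0$ and negative square satisfies*
$$|\langle c_1(\mathfrak s),\Sigma\rangle|+\Sigma\cdot\Sigma\le 2g-2 .$$

*Proof.* The Euler number of the positive spinor bundle is $d(\mathfrak s)=0$, which gives the first claim. When $b_1\le 1$, a surface violating the inequality would give a nonzero invariant with an insertion divisible by $U^g$, by [OS1, Theorem 1.3]. ∎

Theorem 1.1 also removes the simple type hypothesis from Feehan and Leness's results on Witten's formula for Donaldson invariants [FL2]. Their gluing hypothesis is unaffected.

**Method.** In [T2], Taubes perturbed the Seiberg–Witten equations on a general four-manifold by a large multiple of a self-dual harmonic form, which may have zeros. We apply this perturbation to a $U(2)$ connection with two spinors. A circle rotates the second spinor, and its fixed points are pairs of ordinary monopoles. Localization then forces the square of an extremal positive-dimensional invariant to vanish. There are two obstacles.

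1. Equations with several spinors need not have compact moduli spaces [HW]. We show that Taubes's perturbation opens a gap in the possible norms of the spinors, and we keep only the solutions below the gap.
2. Instanton bubbling produces further fixed points. We add finitely many parameters to the equations so that the relevant cycles become boundaries *inside the fixed set*. Their contributions then vanish formally, and no gluing theorem for instantons is needed.

Circle actions on nonabelian monopoles go back to [PT], [OT] and [FL1], and localization by rotating several spinors appears in [DGP]. The algebraic model for our moduli space is a Quot scheme on a surface, whose fixed loci give products of Seiberg–Witten invariants [OP], [Li]; see also [MOP]. Our weak limits forget the bubbling points, as in [Se].

Homology and cohomology have rational coefficients unless indicated otherwise. $H_c^*$ denotes sheaf cohomology with compact supports.

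## 2. Reduction to a quadratic relation

We use four standard facts.

- The space $\mathcal B(\mathfrak s)$ of irreducible configurations modulo gauge has cohomology $\mathbb A(X)\otimes\mathbb Q$.
- For a fixed metric and generic perturbation, only finitely many Seiberg–Witten moduli spaces are nonempty.
- Let a loop $\gamma$ be primitive in $H_1(X;\mathbb Z)/\text{torsion}$, and let $X'$ be obtained by surgery on it. The belt sphere is null-homologous, $b_1(X')=b_1(X)-1$ and $b^+(X')=b^+(X)$. For corresponding spin$^c$ structures, $SW_{X,\mathfrak s}(a\gamma)=\pm SW_{X',\mathfrak s'}(a)$ [OS2, Proposition 2.2].
- Each function $SW_{X,\mathfrak s}$ also occurs as an invariant of $X\#\overline{\mathbb{CP}}{}^2$ [FS], [OS1, Theorem 2.2].

Suppose Theorem 1.1 is false, and take a counterexample $X$ with least $b_1$. By the surgery formula, all invariants $SW_{X,\mathfrak s}(U\gamma a)$ with $\gamma\in H_1(X;\mathbb Z)$ vanish. Write $M(\mathfrak s)$ for a regular moduli space. Then, for $i\ge1$,
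$$U^i\cap[M(\mathfrak s)]\neq0\ \text{ in }H_*(\mathcal B(\mathfrak s))\quad\Longrightarrow\quad SW_X(\mathfrak s)\ne0\ \text{ and }\ d(\mathfrak s)\ge 2i. \tag{2.1}$$

In particular, some $\mathfrak s$ has $d(\mathfrak s)=2i>0$. Blow up $i$ times, with exceptional classes $e_1,\dots,e_i$. A spin$^c$ structure with Chern class $c_1(\mathfrak s)+3\sum e_j$ has $d=0$, so the blow-up is almost complex. It is still a counterexample with least $b_1$. We may therefore assume that $X$ satisfies (2.1) and has an almost complex structure $J$. We use $J$ only to fix orientations.

Let $2k>0$ be the largest value of $d(\mathfrak s)$ with $SW_X(\mathfrak s)\ne0$, and put
$$\mathcal S=\{\mathfrak s:\ d(\mathfrak s)=2k,\ SW_X(\mathfrak s)\neq0\}.$$
This set is finite. Fix $\mathfrak s\in\mathcal S$ whose Chern class is an extreme point of the convex hull of $c_1(\mathcal S)$ in $H^2(X;\mathbb R)$. Let $\mathcal T$ be the torsion subgroup of $H^2(X;\mathbb Z)$.

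**Proposition 2.1.** *For every $\tau\in\mathcal T$,*
$$\sum_{\substack{\tau_1,\tau_2\in\mathcal T\\ \tau_1+\tau_2=\tau}}SW_X(\mathfrak s+\tau_1)\,SW_X(\mathfrak s+\tau_2)=0 .$$

This says that the function $\tau\mapsto SW_X(\mathfrak s+\tau)$ on the finite abelian group $\mathcal T$ has convolution square zero. Its Fourier transform therefore vanishes, contradicting $SW_X(\mathfrak s)\ne0$. So Proposition 2.1 implies Theorem 1.1. We now fix $\tau$ and prove the proposition.

## 3. The equations and the gap

Fix a metric compatible with $J$ and a spin$^c$ connection for $\mathfrak s$. Let $S^\pm$ be the spinor bundles and $\rho$ the Clifford multiplication. Choose a self-dual harmonic form $\omega\not\equiv0$. The Hermitian endomorphism $H=\rho(i\omega)$ of $S^+$ has eigenvalues $\pm h$, where $h$ is a positive constant times $|\omega|$. The zero set of $h$ has measure zero [Bä].

A *configuration* $x=(E,A,\Phi)$ consists of:

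- a Hermitian rank two bundle $E$ with $c_1(E)=\tau$ and $c_2(E)=-\ell\le0$;
- a unitary connection $A$ on $E$;
- a pair $\Phi=(\Phi_1,\Phi_2)$ of sections of $S^+\otimes E$.

We call $\ell$ the *level*. It determines $E$ up to isomorphism. Let $\mu(\Phi)$ be the part of $\Phi_1\Phi_1^*+\Phi_2\Phi_2^*$ that is trace-free in the $S^+$ factor. For $r\geq1$ and a trace-free Hermitian endomorphism $\eta$ of $S^+$ with $|\eta|\le1$, set
$$\mathfrak F(x)=\Big(\rho(F_A^+)-\mu(\Phi)+(rH+\eta)\otimes1,\ \ D_A\Phi_1,\ \ D_A\Phi_2\Big).$$
The circle $G=S^1$ acts by $z\cdot(A,\Phi_1,\Phi_2)=(A,\Phi_1,z\Phi_2)$, and $\mathfrak F$ is equivariant.

Let $i_0$ be the complex index of the Dirac operator of $\mathfrak s$. Since $c_1(E)$ is torsion, the linearization of $\mathfrak F$, with gauge fixing, has real index
$$\big(8c_2(E)-4(1-b_1+b^+)\big)+4\big(2i_0-c_2(E)\big)=8k-4\ell . \tag{3.1}$$

Call $x$ *good* if the section $\Phi_1\wedge\Phi_2$ of $S^+\otimes S^+\otimes\det E$ is not identically zero. The components of $\Phi$ then span $E$ on a nonempty open set, so the gauge group acts freely at $x$.

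Call $x$ *split* if $(E,A)=(L_1,B_1)\oplus(L_2,B_2)$ with $\Phi_j\in\Gamma(S^+\otimes L_j)$. For split $x$, the equation $\mathfrak F(x)=0$ says that each $(B_j,\Phi_j)$ solves the Seiberg–Witten equations for $\mathfrak s\otimes L_j$:
$$\mathfrak f(B,\phi):=\big(\rho(F_B^+)-(\phi\phi^*)_0+rH+\eta,\ D_B\phi\big)=0 . \tag{3.2}$$

The integral estimate in the next lemma is modeled on [T2, §3].

**Lemma 3.1 (the gap).** *There is $C_0$ such that the following hold for all sufficiently large $r$, all $\eta$ and all levels.*

*(a) Every solution of $\mathfrak F=0$ with $\|\Phi\|_{L^4}^2\le C_0r$ is good and has $\|\Phi\|_{L^4}^2<C_0r$.*

*(b) Every split solution has $\|\Phi\|_{L^4}^2<C_0r$.*

*Proof.* The constants $C_1,\dots,C_4$ below are independent of $C_0$, $r$, $\eta$ and $\ell$.

Put $T=\rho(F_A^+)$. The Weitzenböck formula is $D_A^*D_A=\nabla_A^*\nabla_A+\mathcal R+T$, where $\mathcal R$ depends only on the background data. For a solution it gives
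$$0=\int_X|\nabla_A\Phi|^2+\langle\mathcal R\Phi,\Phi\rangle+\langle T,\ T+(rH+\eta)\otimes1\rangle .$$
The integral of $\langle T,H\otimes1\rangle$ is a multiple of $\int\operatorname{tr}F_A\wedge\omega$, which vanishes because $c_1(E)$ is torsion. Hence
$$\|\nabla_A\Phi\|_{L^2}^2+\|\mu(\Phi)-rH\otimes1\|_{L^2}^2\le C_1\big(1+\|\Phi\|_{L^2}^2\big). \tag{3.3}$$

Let $\Omega$ be the set where $h=0$ or $|\mu(\Phi)-rH\otimes1|>rh/2$. At a point outside $\Omega$, use an eigenbasis of $H$ to write $\Phi=(\alpha,\beta)$, with $\alpha,\beta\in\operatorname{Hom}(\mathbb C^2,E)$. The first row of blocks of $\mu(\Phi)-rH\otimes 1$ is
$$\big(\tfrac12(\alpha\alpha^*-\beta\beta^*)-rh,\ \ \alpha\beta^*\big).$$
Thus $rh\le\alpha\alpha^*-\beta\beta^*\le3rh$ and $|\alpha\beta^*|\le rh/2$. It follows that $\alpha$ is invertible, with inverse of operator norm at most $(rh)^{-1/2}$. Then $|\beta|^2\le rh/4$ and $|\alpha|^2\le 6rh+|\beta|^2$. Therefore
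$$\Phi_1\wedge\Phi_2\ne0\quad\text{and}\quad|\Phi|^2\le7rh\qquad\text{outside }\Omega. \tag{3.4}$$

Suppose $\|\Phi\|^2_{L^4}\le C_0r$. The right side of (3.3) is then $O(r)$. So for each $\epsilon>0$,
$$\operatorname{vol}\Omega\le\operatorname{vol}\{h\le\epsilon\}+O(r^{-1}\epsilon^{-2}),$$
with implied constant depending on $C_0$. Hence $\operatorname{vol}\Omega\to0$ uniformly as $r\to\infty$. For large $r$, (3.4) shows that the solution is good and that
$$\|\Phi\|_{L^2}^2\le7r\int_Xh+(\operatorname{vol}\Omega)^{1/2}C_0r\le C_2r .$$
Now (3.3) and the Kato and Sobolev inequalities give $\|\Phi\|_{L^4}^2\le C_3r$.

For a split solution, the usual maximum principle for (3.2) gives $\|\Phi\|^2_{L^4}\le C_4r$. Take $C_0>\max(C_3,C_4)$. ∎

Fix such $C_0$ and $r$. Then fix a generic $\eta$, so that for every line bundle $L$ the moduli space $M(L)$ of (3.2) is regular and has no reducibles. Only finitely many $M(L)$ are nonempty. Since $b^+>1$, they compute the invariants of $X$.

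## 4. Perturbations and compactness

### 4.1. Elementary perturbations

A *probe* consists of a Hermitian line bundle with connection $(L,B)$, a smooth section $\xi$ of $S^+\otimes L$, and an index $j\in\{1,2\}$. It is *untwisted* if $(L,B)$ is trivial. Its *field* at a configuration $x$ is
$$v=(\nabla^*\nabla+1)^{-1}(\xi^*\Phi_j)\in\Gamma(L^*\otimes E).$$
Here $\xi^*$ contracts the $S^+$ factor, and $\nabla$ is induced by $A$ and $B$. Kato's inequality gives $|v|\le(\Delta+1)^{-1}|\xi^*\Phi_j|$. Together with integration by parts, this yields
$$\|v\|_{C^0}+\|\nabla v\|_{L^2}\le C\|\xi\|_{C^0}\|\Phi\|_{L^4}, \tag{4.1}$$
with $C$ independent of the bundles and connections.

An *elementary perturbation* is a term of one of two kinds, to be added to $\mathfrak F$:

- $\psi\otimes v$ in the $i$-th Dirac equation, where $\psi\in\Gamma(S^-\otimes L)$;
- $\theta\otimes vv'^*+\theta^*\otimes v'v^*$ in the curvature equation, where $\theta\in\Gamma(\mathfrak{sl}(S^+))$ and $v,v'$ are fields of probes with the same $(L,B)$.

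Each involves two indices in $\{1,2\}$. Call it *pure* if they agree and *mixed* otherwise. The circle acts on perturbations by $(z\cdot\sigma)(x)=z\cdot\sigma(z^{-1}\cdot x)$. It fixes the pure ones. For a mixed one it multiplies $\psi$ or $\theta$ by $z^{\pm1}$.

For Fredholm theory we use $W^{3,2}$ configurations, $W^{4,2}$ gauge transformations and $W^{2,2}$ targets. The operator $\nabla^*\nabla+1:W^{3,2}\to W^{1,2}$ is polynomial in $A$, and its inverse is bounded on bounded sets of connections. So an elementary perturbation is a smooth gauge-equivariant map into $W^{3,2}$, with each derivative bounded on bounded sets. Its linearization is compact as a map into $W^{2,2}$.

Fix a sequence of untwisted probes, with fields $v_1,v_2,\dots$, whose sections $\xi$ are $C^0$-dense for each of the two indices. The *coordinates* of a configuration are the numbers
$$\int_X\langle v_a,v_b\rangle\,\varphi,\qquad\int_X\langle\nabla_Av_a,v_b\rangle\wedge\varphi' ,$$
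and their complex conjugates. Here $\varphi$ and $\varphi'$ run through countable dense sets of smooth 4-forms and 3-forms. The coordinates are gauge invariant, and each has weight $0$ or $\pm1$ under $G$.

**Lemma 4.1.** *Let $x$ be a smooth good configuration.*

*(a) The fields $v_a$ span every fiber of $E$.*

*(b) Any smooth configuration with the same coordinates is isomorphic to $x$.*

*Proof.* (a) Suppose $e\in E_o$ is orthogonal to every $v_a(o)$. The section $w=(\nabla_A^*\nabla_A+1)^{-1}(\delta_oe)$ is integrable, smooth away from $o$, and orthogonal to every $\xi^*\Phi_j$. So it vanishes on the open set where the components of $\Phi$ span $E$. By unique continuation [Ar], it vanishes on $X\setminus\{o\}$. Hence $w=0$ and $e=0$.

(b) The two configurations have the same functions $\langle v_a,v_b\rangle$ and the same 1-forms $\langle\nabla v_a,v_b\rangle$. By (a), matching their fields defines a smooth unitary isomorphism preserving the connections. It preserves the spinors because $(\nabla^*\nabla+1)v=\xi^*\Phi_j$. ∎

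By (a) and a partition of unity, the values at a smooth good configuration of the elementary perturbations built from the $v_a$ span all smooth sections of the target. At a good split configuration, the mixed ones span the off-diagonal part of the target.

### 4.2. Compactness

For an elementary perturbation $\sigma$, let $\|\sigma\|_m$ be the product of the $C^m$ norms of the sections defining it, namely $\xi,\psi$ or $\xi,\xi',\theta$. Call a sequence $(\sigma_j)$ *summable* if all but finitely many terms use untwisted probes and $\sum_j\|\sigma_j\|_m<\infty$ for every $m$.

We say that $x_n$ *converges weakly* to $x$ if two conditions hold. First, $\Phi_n$ and $F^+_{A_n}$ are uniformly bounded. Second, there are a finite set $Z$ and unitary isomorphisms $g_n:E\to E_n$ over $X\setminus Z$ such that $g_n^*(A_n,\Phi_n)\to(A,\Phi)$ in $C^\infty_{\rm loc}(X\setminus Z)$.

The norm $\|\Phi\|_{L^4}$ is continuous under weak convergence. If the limit is good, then $x_n$ is good for large $n$.

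**Proposition 4.2.** *Let $(\sigma_j)$ be summable. Let $x_n$ be smooth configurations with $\|\Phi_n\|_{L^4}$ bounded and*
$$\mathfrak F(x_n)+\sum_js_{nj}\,\sigma_j(x_n)=0,$$
*where the real numbers $s_{nj}$ are uniformly bounded and $s_{nj}\to s_j$. Then the levels are bounded. A subsequence of constant level $\ell$ converges weakly to a smooth solution $x$ of the equation with coefficients $s_j$, and all coordinates converge. The level of $x$ is at least $\ell$. If it equals $\ell$, the convergence is smooth on $X$ modulo gauge.*

*Proof.* We use two theorems of Uhlenbeck. There is $\epsilon_0>0$ such that a connection on a small ball with $\int|F|^2<\epsilon_0$ is gauge equivalent to $d+a$, with
$$d^*a=0,\qquad\|a\|_{L^4}+\|\nabla a\|_{L^2}\le C\|F\|_{L^2}$$
[U1]. The same holds, with $a\in W^{1,2}$ on the whole ball, for a connection given only on the punctured ball [U2, §2]. Neither theorem requires a field equation.

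*Step 1: uniform bounds.* By (4.1), the perturbation terms are uniformly bounded. Thus $D_A\Phi$ and $\rho(F_A^+)-\mu(\Phi)$ are uniformly bounded along the sequence. Pointwise,
$$\operatorname{Re}\langle D_A^*D_A\Phi,\Phi\rangle=|D_A\Phi|^2+d^*\vartheta,\qquad|\vartheta|\le C|D_A\Phi||\Phi| .$$
For $w=|\Phi|^2$, the Weitzenböck formula therefore gives
$$(\Delta+1)w\le C(1+w)+2d^*\vartheta .$$
The operator $(\Delta+1)^{-1}$ preserves positivity and maps $L^3$ to $C^0$. The operator $(\Delta+1)^{-1}d^*$ is bounded on $C^0$. So
$$\|w\|_{C^0}\le C\big(1+\|w\|_{L^2}^{2/3}\|w\|_{C^0}^{1/3}+\|w\|_{C^0}^{1/2}\big).$$
This bounds $\Phi$, and hence $F_A^+$, uniformly. The Chern–Weil identity
$$\|F_A^-\|_{L^2}^2=\|F_A^+\|_{L^2}^2-8\pi^2\ell \tag{4.2}$$
then bounds both $\ell$ and $\|F_A\|_{L^2}$.

*Step 2: local estimates.* Work in an Uhlenbeck gauge on a ball of small energy. For a cutoff function $\chi$, the expression
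$$(d^*+d^+)(\chi a)+(a\wedge\chi a)^+$$
is bounded in $L^4$. Since $a$ is small in $L^4$, the operator acting on $\chi a$ is a small perturbation of $d^*+d^+$, both from $W^{1,2}$ to $L^2$ and from $W^{1,3}$ to $L^3$. This gives interior $W^{1,3}$ regularity and bounds for $a$, even if $a$ is initially only in $W^{1,2}$.

Then $a\wedge a$ is bounded in $L^6$. So $a$ is bounded in $W^{1,6}\subset C^0$, and then in $W^{1,8}$, on smaller balls. The Dirac equations bound $\Phi$ in $W^{1,8}$.

Suppose $a$ and $\Phi$ are bounded in $W^{m,8}$, with $m\ge1$. The equation $(\nabla^*\nabla+1)v=\xi^*\Phi_j$ and (4.1) give interior $W^{m+1,8}$ bounds for each probe field. For untwisted probes these bounds are linear in $\|\xi\|_{C^m}$. By summability, the total perturbation is bounded in $W^{m,8}$. The first-order equations then bound $a$ and $\Phi$ in $W^{m+1,8}$. By induction, all derivatives are bounded in the interior.

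*Step 3: the limit.* Pass to a subsequence of constant level for which the measures $|F_{A_n}|^2$ converge. Let $Z$ be the finite set of atoms of mass at least $\epsilon_0$. Step 2 and the usual patching of gauges [DK, §4.4.2] give a subsequence converging smoothly on $X\setminus Z$. By a diagonal argument, the countably many probe fields in use converge as well.

Near a point of $Z$, put the limit connection in the gauge of [U2]. Its self-dual curvature is bounded, so Step 2 gives $a\in W^{1,8}$. The limiting spinors are bounded. The limiting probe fields are bounded and have square-integrable derivative. There are cutoff functions vanishing near the point whose gradients tend to zero in $L^2$, so the equations for these sections hold weakly across the point.

The induction of Step 2 now makes everything smooth on an extended bundle $E$. Since $\nabla^*\nabla+1$ is injective, the limiting fields are the probe fields of the limit. So the limit solves the stated equation. The coordinates converge by (4.1).

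*Step 4: the level.* Removing finitely many points does not change $H^2(X;\mathbb Z)$, so $c_1(E)=\tau$. The norms $\|F^+_{A_n}\|_{L^2}$ converge to $\|F_A^+\|_{L^2}$, while energy at least $\epsilon_0$ is lost at each point of $Z$. By (4.2), the level strictly increases if $Z\neq\emptyset$. ∎

The same bootstrapping shows that every $W^{3,2}$ solution of such an equation is gauge equivalent to a smooth one.

## 5. Enlarging the abelian moduli spaces

Probes and elementary perturbations also make sense for a line bundle with one spinor. Let $Q$ be a finite-dimensional real vector space linearly parametrizing finite combinations of these abelian perturbations. Write $\mathcal B(L)=\mathcal B(\mathfrak s\otimes L)$.

Let $N(L)$ be the set of pairs $(\sigma,[B,\phi])\in Q\times\mathcal B(L)$ such that $(\mathfrak f+\sigma)(B,\phi)=0$ and the linearization, including the $Q$ directions, is surjective. It is a finite-dimensional manifold. The origin is a regular value of $N(L)\to Q$, with fiber $M(L)$.

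**Lemma 5.1.** *One can choose $Q$ so that, for every $L$, each class in $H_*(M(L))$ that vanishes in $H_*(\mathcal B(L))$ also vanishes in $H_*(N(L))$.*

*Proof.* Enlarging $Q$ preserves the conclusion, and only finitely many $M(L)$ are nonempty. So it suffices to treat one $L$.

Give $\mathcal B(L)$ its $C^\infty$ topology. Since $H_*(M(L))$ is finite-dimensional, there is a compact set $K\subset\mathcal B(L)$ containing $M(L)$ in which all the classes in question vanish. We will extend the inclusion $M(L)\to N(L)$ to a continuous map $K\to N(L)$.

Let $c=[B,\phi]\in K$, and use $(L,B,\phi)$ itself as a probe. Its field at $(B,\phi)$ is the function
$$v=(\Delta+1)^{-1}|\phi|^2,$$
which is everywhere positive. Hence every smooth section of the target is uniquely of the form $(2\theta v^2,\psi v)$, with $\theta$ trace-free Hermitian. It is therefore the value at $c$ of a sum of two elementary perturbations.

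Apply this to $-\mathfrak f(B,\phi)$. We obtain a perturbation $\sigma_c$ with
$$(\mathfrak f+\sigma_c)(c)=0,\qquad\sigma_c=0\ \text{ if }c\in M(L).$$
It does not depend on the representative of $c$. It depends continuously on $c$, in the $C^1$ norm on bounded sets of $W^{3,2}$ configurations.

By compactness of $K$, there is a finite-dimensional space $Q'$ of perturbations such that, for every $c\in K$, the map
$$(e,\sigma')\longmapsto(\mathfrak f+\sigma_c+\sigma')(c+e) \tag{5.1}$$
has surjective derivative at $(0,0)$. Here $e$ lies in the Coulomb slice at $c$, and $\sigma'\in Q'$. Let $W_c$ be the orthogonal complement of the kernel of this derivative, for gauge-invariant Sobolev norms. The restrictions of the derivatives to the spaces $W_c$ have uniformly bounded inverses.

Choose a fine finite partition of unity $\{\chi_i\}$ on $K$ and points $c_i\in\operatorname{supp}\chi_i$. Take $c_i\in M(L)$ whenever that support meets $M(L)$. Then
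$$\tilde\sigma_c=\sum_i\chi_i(c)\,\sigma_{c_i}$$
vanishes for $c\in M(L)$. It is as $C^1$-close to $\sigma_c$ as we wish, uniformly in $c$.

Replace $\sigma_c$ by $\tilde\sigma_c$ in (5.1). The inverse function theorem gives a unique small zero $(e_c,\sigma'_c)\in W_c$. This zero is regular and irreducible, depends continuously on $c$, and equals $(0,0)$ for $c\in M(L)$. Let $Q$ be spanned by $Q'$ and the $\sigma_{c_i}$. The required map is $c\mapsto(\tilde\sigma_c+\sigma'_c,[c+e_c])$. ∎

Fix such a $Q$ of even dimension, and give it a complex structure.

## 6. The moduli space

### 6.1. Parameters and transversality

Each abelian elementary perturbation defines a pure perturbation of index $1$ and a pure perturbation of index $2$. Thus $P_0=Q\oplus Q$ parametrizes $G$-invariant perturbations of $\mathfrak F$. At a split configuration, the $j$-th copy of $Q$ perturbs only the $j$-th summand, exactly as in Section 5.

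Consider ordered pairs $(L_1,L_2)$ with $c_1(L_1)+c_1(L_2)=\tau$ and $c_1(L_1)\cdot c_1(L_2)\le0$. Call a pair *principal* if both Chern classes are torsion. There are finitely many principal pairs, and they lie at level zero.

Along $M(L_1)\times M(L_2)$, the linearization of $\mathfrak F$ is the sum of two surjective abelian operators and an off-diagonal operator. By the remark after Lemma 4.1 and compactness, finitely many mixed perturbations span the off-diagonal cokernels at all these points, for all principal pairs. These perturbations and their rotations are parametrized, real-linearly and equivariantly, by $P_+=\mathbb C^m$ with the weight-one action of $G$.

Put $P=P_0\oplus P_+$, and write $\sigma_p$ for the perturbation given by $p\in P$. We add the complex coordinates of $P_+$ to our list of coordinates. Call a pair $(p,x)$ *moving* if some coordinate of weight one is nonzero.

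We need one more perturbation to make the moving solutions regular. Enumerate the triples $(f_j,\chi_j,\sigma_j)$ of the following kind:

- $f_j$ is a coordinate of weight one;
- $\chi_j$ belongs to a fixed countable family of smooth functions $(0,\infty)\to[0,1]$ with compact supports and no common zero;
- $\sigma_j$ is an elementary perturbation built from the $v_a$, with $\psi$ or $\theta$ in a fixed countable $C^\infty$-dense set.

Define
$$q_j(p,x)=\chi_j(|f_j|)\,\Big(\frac{f_j}{|f_j|}\cdot\sigma_j\Big)(x),$$
extended by zero where $f_j(p,x)=0$. Each $q_j$ is smooth and $G$-equivariant, and vanishes near every non-moving pair.

Choose $\epsilon_j>0$ so small that $\epsilon_j\|\sigma_j\|_j\le 2^{-j}$, and that $\epsilon_jq_j$ has $C^j$ norm at most $2^{-j}$ on the ball of radius $j$ about a fixed reference pair at each level $\ell\le j$. For $\lambda$ in the Banach space of absolutely summable real sequences, consider the equation
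$$\mathfrak F(x)+\sigma_p(x)+\sum_j\lambda_j\epsilon_j\,q_j(p,x)=0. \tag{6.1}$$
Its left side is smooth in $(\lambda,p,x)$. The last sum and its derivative vanish at non-moving pairs.

The perturbation in (6.1) is a combination of one fixed summable sequence of elementary perturbations. The coefficients are bounded in terms of $|p|$ and $\|\lambda\|$, and are continuous functions of $\lambda$, $p$ and the coordinates. Proposition 4.2 therefore applies to (6.1), and its limits again solve (6.1).

**Lemma 6.1.** *There is $\lambda$ with the following properties.*

*(a) At every level, the good moving solutions $(p,x)$ of (6.1) are regular, with $p$ treated as a variable.*

*(b) Every solution with $p=0$ and $\|\Phi\|_{L^4}^2\le C_0r$ is good and has $\|\Phi\|_{L^4}^2<C_0r$.*

*Proof.* At a good moving solution, the values of the $q_j$ span a dense subspace of the target, by Lemma 4.1(a). The linearization in $x$ has closed range of finite codimension. So the linearization in $(\lambda,p,x)$ is surjective, and the Sard–Smale theorem gives (a) for a residual set of $\lambda$.

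Property (b) holds for all small $\lambda$. Otherwise, apply Proposition 4.2 to a sequence of counterexamples with $\lambda\to0$. The limit solves $\mathfrak F=0$. By Lemma 3.1 it is good and satisfies the strict inequality. So do the late terms of the subsequence, a contradiction. ∎

Fix such a $\lambda$.

### 6.2. Topology

Let $\mathcal Y$ be the set of isomorphism classes of good solutions $(p,x)$ of (6.1), of all levels. For any solution, good or not, put
$$\iota(p,x)=\big(p,\ \|\Phi\|_{L^4},\ \text{all coordinates}\big)\in P\times\mathbb R\times\mathbb C^{\mathbb N}.$$
By Lemma 4.1(b), $\iota$ is injective on $\mathcal Y$. Give $\mathcal Y$ the induced separable metrizable topology. The action of $G$ is continuous.

**Lemma 6.2.** *The space $\mathcal Y$ is locally compact. The level is locally bounded, and the set of points of level at least $\ell$ is closed. On each level, the topology is the usual moduli space topology.*

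*Proof.* Suppose $\iota(y_n)\to\iota(y)$, where $y\in\mathcal Y$ and the $y_n$ are arbitrary solutions. By Proposition 4.2, every subsequence has a weakly convergent subsequence. Its limit is $y$, by Lemma 4.1(b). In particular, $y_n$ is good for large $n$.

Thus $\iota(y)$ has a closed neighborhood on which $p$ and $\|\Phi\|_{L^4}$ are bounded, and whose preimage contains only good solutions. This preimage is compact by Proposition 4.2. The other assertions follow from the statements about levels in that proposition. ∎

A moving point of $\mathcal Y$ has trivial stabilizer. A non-moving point is fixed by $G$, since $\iota$ is injective.

At a fixed point we have $p\in P_0$. Invariance under $-1\in G$ gives a parallel unitary automorphism $g$ of $E$ with $g\Phi_1=\Phi_1$ and $g\Phi_2=-\Phi_2$. Both spinors are nonzero, so the eigenbundles of $g$ split the configuration. Conversely, every good split solution with $p\in P_0$ is fixed. Hence $\mathcal Y^G$ is the disjoint union, over pairs $(L_1,L_2)$, of the good parts of the products of the $Q$-parametrized abelian moduli spaces.

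This description also holds topologically. Along a convergent sequence of fixed points, the abelian curvatures are bounded in $L^2$ and have uniformly bounded self-dual parts. Hodge theory bounds them in $L^8$. So no energy concentrates, and the configurations converge smoothly together with their splittings.

Define $Y\subset\mathcal Y$ by deleting:

1. the points with $p=0$ and $\|\Phi\|^2_{L^4}\ge C_0r$;
2. the fixed points that do not lie in a product $N(L_1)\times N(L_2)$;
3. for principal pairs, the fixed points at which the full linearization of (6.1) is not surjective.

These sets are closed and invariant. So $Y$ is a locally compact $G$-space. Put $n=\dim_{\mathbb R}P+8k$. The space $Y$ has four properties that we will use.

**(Y1)** The equivariant map $p:Y\to P$ has compact zero set.

Indeed, the second and third deletions do not meet $p=0$. By Lemma 6.1(b), the zero set consists of *all* solutions with $p=0$ and $\|\Phi\|_{L^4}^2\le C_0r$. It is compact by Proposition 4.2.

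**(Y2)** The action is free off $Y^G$. The level-$\ell$ part of $Y\setminus Y^G$ is a smooth manifold of dimension $n-4\ell$, by (3.1) and Lemma 6.1(a).

**(Y3)** The fixed set is a topological disjoint union of manifolds $V(L_1,L_2)$, each open in $N(L_1)\times N(L_2)$. The origin is a regular value of $p:V(L_1,L_2)\to P_0$, with fiber $M(L_1)\times M(L_2)$. For a non-principal pair,
$$V(L_1,L_2)\supset\big(N(L_1)\times M(L_2)\big)\cup\big(M(L_1)\times N(L_2)\big).$$

Here the first deletion removes no fixed point, by Lemma 3.1(b). The displayed points are good because the spinor of a point of $M(L)$ is nonzero on a dense set, by unique continuation.

**(Y4)** For a principal pair, $Y$ is a smooth $G$-manifold of dimension $n$ near $V(L_1,L_2)$. We have $\dim V(L_1,L_2)=\dim P_0+4k$. The action makes the normal bundle a complex bundle of weight one and rank $m+2k$.

### 6.3. The point class

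**Lemma 6.3.** *There is a class $u\in H^2(Y/G)$ whose restriction to each $M(L_1)\times M(L_2)$ is $U_1+U_2$, the sum of the point classes of the factors.*

*Proof.* Fix $o\in X$. Parallel transport along minimizing geodesics identifies $\det E$ with its fiber at $o$, away from the cut locus, which has measure zero. So $\Phi_1\wedge\Phi_2$ defines a nonzero element of $\mathcal H\otimes\det E_o$, where $\mathcal H=L^2(X;S^+\otimes S^+)$. This gives a $G$-invariant map
$$\delta:Y\to\mathbb P(\mathcal H).$$

To prove continuity, it suffices to show that $\delta$ converges along a subsequence of any weakly convergent sequence. Let $g_n$ be the isomorphisms over $X\setminus Z$. The determinant connections have uniformly bounded self-dual curvature. Abelian gauge fixing gives unitary isomorphisms $h_n:\det E\to\det E_n$ over all of $X$ such that
$$a_n=h_n^*\det A_n-\det A$$
is bounded in $W^{1,8}$. After passing to a subsequence, $a_n\to a$ uniformly.

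The circle-valued functions $\zeta_n=h_n^{-1}\det g_n$ satisfy $\zeta_n^{-1}d\zeta_n\to-a$ locally uniformly on $X\setminus Z$. A subsequence converges to a function $\zeta$ with $\zeta^{-1}d\zeta=-a$. Since $a$ is continuous on $X$, $\zeta$ extends to a $C^1$ function on $X$.

Under the isomorphisms $h_n\zeta$, the determinant connections converge uniformly on $X$. The sections $\Phi_1\wedge\Phi_2$ converge boundedly almost everywhere. Hence $\delta$ converges.

On $M(L_1)\times M(L_2)$, the bundle $\delta^*\mathcal O(1)$ has fiber $(L_1)_o\otimes(L_2)_o$. It is the tensor product of the two base-point line bundles. Take $u$ to be its first Chern class, with the sign convention used for $U$. ∎

### 6.4. Orientations

We use Donaldson's method [Do]. The structure $J$ makes $\Lambda^1$ and $\Lambda^0\oplus\Lambda^+$ complex bundles for which the symbol of $d^*\oplus d^+$ is complex linear. The spinor bundles and $P$ are complex too. Call the resulting complex structures on the domain and target $I$.

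The gauge-fixed linearization $\mathcal D$ of (6.1) is $I$-linear modulo compact operators. The segment from $\mathcal D$ to its $I$-linear part consists of Fredholm operators, so it orients $\det\mathcal D$. This rule is gauge invariant and compatible with direct sums.

The rule orients the regular level-zero part of $Y$. It also orients $N(L)$ and $M(L)$, and hence $V(L_1,L_2)$. On $M(L)$ it gives the Seiberg–Witten orientation for a single homology orientation, independent of $L$. We use that homology orientation.

**Lemma 6.4.** *For a principal pair, the orientations of $Y$ and $V(L_1,L_2)$ orient the normal bundle. This orientation differs from the complex orientation in (Y4) by a sign that is the same at all points and for all principal pairs.*

*Proof.* At a fixed point, $G$ acts on the domain and target of $\mathcal D$, after composing with the gauge transformation $\operatorname{diag}(1,z^{-1})$. The normal space is the kernel of the surjective operator $\mathcal D^\perp$ between the non-invariant summands. On these summands, the element $i\in G$ defines a second complex structure $I'$, which commutes with $I$.

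The segment from $\mathcal D^\perp$ to its $I$-linear part $\mathcal D_0^\perp$ consists of $I'$-linear operators. The endpoint preserves the subspaces on which $I'=I$ and $I'=-I$. So the two orientations differ by $(-1)^b$, where $b$ is the complex index of $\mathcal D_0^\perp$ on the second subspace.

By the index theorem, $b$ depends on $L_1$ and $L_2$ only through their real Chern classes. These vanish for every principal pair. ∎

## 7. Localization

Choose an integer $N>n$ and put $Y_G=(Y\times S^{2N+1})/G$. Let $t\in H^2(Y_G)$ be the Euler class of the line bundle associated with the weight-one representation. The space $Y^G\times\mathbb{CP}^N$ is closed in $Y_G$.

The next lemma is a form of Kalkman's residue argument [Ka]. It needs no description of $Y$ near the non-principal fixed sets.

**Lemma 7.1.** *There is a linear map $R:H_c^{n-2}(Y^G\times\mathbb{CP}^N)\to\mathbb Q$ with the following properties.*

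*(a) $R$ vanishes on restrictions of classes in $H_c^{n-2}(Y_G)$.*

*(b) There is a sign $\varepsilon$ such that $R([y]\,t^{m+2k-1})=\varepsilon$ for every principal pair and every $y\in V=V(L_1,L_2)$. Here $[y]\in H_c^{\dim V}(V)$ is Poincaré dual to the point $y$.*

*Proof.* Let $W=(Y\setminus Y^G)/G$. Its level-zero part $W_0$ is an open subset and an oriented $(n-1)$-manifold. By Lemma 6.2 and (Y2), $W\setminus W_0$ has a locally finite filtration by closed sets whose successive differences are manifolds of dimension at most $n-5$. Hence $H^i_c(W\setminus W_0)=0$ for $i>n-5$, and
$$H_c^{n-1}(W)\cong H_c^{n-1}(W_0).$$

The complement $O$ of $Y^G\times\mathbb{CP}^N$ in $Y_G$ is an $S^{2N+1}$-bundle over $W$. The Gysin sequence gives $H_c^{n-1}(O)\cong H_c^{n-1}(W)$. Define $R$ as the composite
$$H_c^{n-2}(Y^G\times\mathbb{CP}^N)\xrightarrow{\ \partial\ }H_c^{n-1}(O)\cong H_c^{n-1}(W_0)\xrightarrow{\ \int\ }\mathbb Q ,$$
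where $\partial$ is the connecting map. Exactness gives (a).

The construction is natural for invariant open subsets, so (b) can be computed near $y$. By (Y4), a neighborhood of $y$ is equivariantly diffeomorphic to $\mathbb R^{\dim V}\times\mathbb C^\nu$, with $\nu=m+2k$. Its free quotient is
$$\mathbb R^{\dim V}\times(0,\infty)\times\mathbb{CP}^{\nu-1},$$
and $t$ restricts, up to sign, to the hyperplane class. So $\partial([y]t^{\nu-1})$ integrates to $\pm1$. The sign depends only on the dimensions and on the comparison of normal orientations. It is constant by Lemma 6.4. ∎

**Proof of Proposition 2.1.** Let $\mathrm{Th}_P$ be the equivariant Thom class of $P$. By (Y1), its pullback under $p$ defines a compactly supported class on $Y_G$. Since $k\ge1$, we can form
$$\Theta=p^*\mathrm{Th}_P\cdot u^{2k}\cdot t^{2k-1}.$$
Its degree is $\dim P+4k+(4k-2)=n-2$. By Lemma 7.1(a), its restriction to the fixed set is annihilated by $R$.

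Let $V=V(L_1,L_2)$. On $V$, the map $p$ takes values in $P_0$, and $\mathrm{Th}_P$ restricts on $P_0$ to $\mathrm{Th}_{P_0}\,t^m$. The class $u$ comes from $Y/G$, so its restriction has no term in $t$. Therefore
$$\Theta|_{V\times\mathbb{CP}^N}=\big(p^*\mathrm{Th}_{P_0}\cdot u^{2k}\big)\,t^{m+2k-1}.$$
By (Y3) and Lemma 6.3, the class in parentheses is Poincaré dual to the image in $H_*(V)$ of
$$\sum_{i=0}^{2k}\binom{2k}{i}\,\big(U^i\cap[M(L_1)]\big)\times\big(U^{2k-i}\cap[M(L_2)]\big). \tag{7.1}$$

*Non-principal pairs.* We claim that in each term of (7.1), one factor vanishes in the homology of its configuration space $\mathcal B(L_j)$.

If $i\ne k$, one exponent exceeds $k$. That factor vanishes by (2.1) and the maximality of $k$.

If $i=k$ and neither factor vanishes, then (2.1) puts both $\mathfrak s\otimes L_1$ and $\mathfrak s\otimes L_2$ in $\mathcal S$. Their real Chern classes have midpoint $c_1(\mathfrak s)$, and they are distinct because the pair is not principal. This contradicts the choice of $c_1(\mathfrak s)$ as an extreme point, and proves the claim.

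By Lemma 5.1, the vanishing factor is already zero in $H_*(N(L_j))$. So the term is zero in the homology of $N(L_1)\times M(L_2)$ or of $M(L_1)\times N(L_2)$. Both spaces lie in $V$, by (Y3). Hence $\Theta$ restricts to zero in $H_c^*(V\times\mathbb{CP}^N)$.

*Principal pairs.* Both moduli spaces have dimension $2k$, so only the term $i=k$ survives. It is a zero-dimensional class of total degree
$$\binom{2k}{k}\,SW_X(\mathfrak s\otimes L_1)\,SW_X(\mathfrak s\otimes L_2).$$

Summing over all pairs and using Lemma 7.1(b), we obtain
$$0=R\big(\Theta|_{Y^G\times\mathbb{CP}^N}\big)=\varepsilon\binom{2k}{k}\sum_{\substack{\tau_1,\tau_2\in\mathcal T\\ \tau_1+\tau_2=\tau}}SW_X(\mathfrak s+\tau_1)\,SW_X(\mathfrak s+\tau_2).$$
This proves Proposition 2.1, and with it Theorem 1.1. ∎
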